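\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{bigcor}[bigthm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defn*}{Definition}
\theoremstyle{remark}
\newtheorem*{rmk*}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\om}{\omega}
\newcommand{\ho}{\widehat\omega}
\newcommand{\vp}{\varphi}
\newcommand{\e}{\varepsilon}
\newcommand{\ddc}{dd^c}
\newcommand{\T}{\mathbb T}
\newcommand{\TC}{\mathbb T^{\mathbb C}}
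\newcommand{\Xo}{X^\circ}
\newcommand{\bM}{\mathbf M}
\newcommand{\bE}{\mathbf E}
\newcommand{\bH}{\mathbf H}
\newcommand{\bF}{\mathbf F}
\newcommand{\bJ}{\mathbf J}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cK}{\mathcal K}
\newcommand{\loc}{\mathrm{loc}}

\title[Weighted cscK metrics on klt pairs]{Weighted cscK metrics on klt pairs:\\ strict positivity, uniqueness and coercivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a compact K\"ahler klt pair carries a singular weighted cscK metric if and only if its weighted Mabuchi functional is coercive modulo a maximal torus. No condition is imposed on the positive weight, the K\"ahler class or the resolution. These metrics are exactly the finite energy minimizers, they are unique up to automorphisms, and they dominate a K\"ahler form.
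\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

A K\"ahler class on a compact manifold contains a constant scalar curvature K\"ahler (cscK) metric exactly when its Mabuchi functional is coercive modulo automorphisms \cite{DR,BDL,CC}. Lahdili's $(v,w)$-cscK equation \cite{Lah} widens this problem to include extremal metrics, solitons and extremal Sasaki structures. In the weighted case existence implies coercivity by \cite{AJL}, and the converse was obtained for log-concave $v$ in \cite{DJL,HL}. Jubert and Pan \cite{JP} then proved it for every positive $v$. Their main estimate bounds $\tr_{\ho}\om$ in each $L^p$, $p<\infty$, where $\ho$ is the solution and $\om$ a reference metric.

\smallskip
Less is known on klt varieties. Coercivity was shown to imply existence in the smoothable case by Pan--T\^o--Trusiani \cite{PTT}. Pan--T\^o \cite{PT}, building on Boucksom--Jonsson--Trusiani \cite{BJT}, treated log-concave weights on varieties with a resolution of Fano type. Recently Y.~Liu \cite{Liu} removed the assumption on the singularities for the unweighted equation on polarized varieties. To our knowledge the converse implication, uniqueness, and the regularity of arbitrary minimizers have remained open, even without weights. It is also natural to ask whether a solution dominates a K\"ahler form. This is known for K\"ahler--Einstein metrics and solitons \cite{GGZ,CCH}, by arguments which use a lower Ricci bound that the cscK equation does not supply.

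\subsection*{Main results}
Let $(X,D)$ be a compact klt pair with a K\"ahler form $\om$ and an adapted measure $\mu$, both invariant under a compact torus $\T\subset\Aut_{\rm red}(X,D)$. Put $\Xo=X_{\rm reg}\setminus D$. Let $v>0$ and $w$ be smooth functions on the moment polytope, normalized so that the weighted Mabuchi functional $\bM$ is translation invariant. Weighted extremal metrics correspond to a particular choice of $w$. Definitions are recalled in Section~\ref{s:pre}.

\begin{defn*}
A \emph{singular $(v,w)$-cscK metric} is a current $\ho=\om+\ddc\vp$, with $\vp$ bounded, $\T$-invariant and $\om$-psh, which is a smooth $(v,w)$-cscK metric on $\Xo$ and satisfies $\ho^n\le C\mu$ for some $C$.
\end{defn*}

Our first result extends the estimate of \cite{JP} to klt pairs, with $p=\infty$.

\begin{bigthm}\label{t:A}
Let $\ho=\om+\ddc\vp$, $\sup\vp=0$, be a singular $(v,w)$-cscK metric with moment map $m$, and write $v(m)\ho^n=e^F\mu$. Then
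\[
|\vp|+|F|+\tr_{\ho}\om+|dF|^2_{\ho}+|dm|^2_{\ho}\le C\qquad\text{on }\Xo,
\]
where $C$ depends only on the fixed data and an upper bound for the entropy $\int Fe^F\mu$. In particular $\ho$ is a K\"ahler current, and $C^{-1}\om\le\ho\le C'\frac{\mu}{\om^n}\,\om$ on $\Xo$.
\end{bigthm}

\subsubsection*{Existence, uniqueness and coercivity}
Let $\cE$ be the space of $\T$-invariant $\om$-psh functions of finite energy. We call $\bM$ \emph{$\TC$-coercive} if $\bM(\vp)\ge c\inf_{\gamma\in\TC}\bJ(\gamma\cdot\vp)-C$ on $\cE$ for some $c,C>0$.

\begin{bigthm}\label{t:B}
For every compact K\"ahler klt pair and all weights as above, the following hold.
\begin{enumerate}
\item[(i)] A potential $\vp\in\cE$ minimizes $\bM$ if and only if $\om+\ddc\vp$ is a singular $(v,w)$-cscK metric.
\item[(ii)] If $\T$ is maximal, any two such metrics differ by an element of $\TC$.
\item[(iii)] If $\bM$ is $\TC$-coercive, such a metric exists. The converse holds if $\T$ is maximal.
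\end{enumerate}
\end{bigthm}

For $X$ smooth and $D=0$, part (iii) is the equivalence proved in \cite{JP}.

\subsubsection*{The singular Yau--Tian--Donaldson correspondence}
Fang--Han--Xia \cite[Appendix~A]{FHX} prove that on a polarized klt variety, coercivity of the weighted Mabuchi functional is equivalent to weighted uniform K-stability, both taken relative to a group $\mathbb G$. With $\mathbb G=\TC$, Theorem~\ref{t:B} therefore gives the following.

\begin{bigcor}
Let $(X,L)$ be a polarized klt variety and let $\T$ be maximal. The class of $L$ contains a singular $(v,w)$-cscK metric if and only if $(X,L)$ is weighted $\TC$-uniformly K-stable in the sense of \cite{FHX}.
\end{bigcor}

\begin{rmk*}
The bound $\ho^n\le C\mu$ is not part of the definition in \cite{PT,Liu}, and our converse statements use it. For $D\neq0$ some such condition is needed to fix the cone angles. For $D=0$ it is automatic for K\"ahler--Einstein metrics, but we do not know whether it is automatic in general.
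\end{rmk*}

\subsubsection*{Method}
As in \cite{Liu}, we work on a resolution with a perturbed class and a smoothed measure. Divisors of positive discrepancy then create a negative twist, which spoils both the estimates and the convexity of the Mabuchi functional. The twist is small in $L^1$, an observation taken from \cite{CCH}, and we arrange each argument to need nothing more.

First, we put the Chern--Lu inequality in a divergence form that admits bounded test functions. Second, a truncated Bochner--Kodaira identity bounds the Hessian of $F$ in $L^2$, which allows Moser iteration on the singular space itself. Third, a truncated entropy is almost convex, and this shows that singular solutions are minimizers. Perturbed solutions of intermediate entropy are thereby excluded, and a degree argument produces solutions. (Liu uses Schauder's fixed point theorem at the corresponding step.)

The overall scheme of estimates and the quantity $e^{F/2}|dF|^2$ are due to Chen--Cheng \cite{CC}. The treatment of the weight, including the auxiliary function $|m|^2$, comes from \cite{JP}. Truncation of the entropy and the penalization $\bF_\nu$ below come from Berman--Berndtsson \cite{BB}, and the use of approximate geodesics from Chen--Li--P\u aun \cite{CLP}. Related gradient bounds were obtained by other means in \cite{GSS}, under a lower Ricci bound, and in \cite{FL}, for smooth cscK metrics near the canonical class.

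\subsection*{Organization of the article}
\begin{itemize}
\item Section~\ref{s:pre} fixes the notation and the approximation.
\item Section~\ref{s:est} contains the a priori estimates.
\item Section~\ref{s:conv} shows that singular solutions minimize $\bM$.
\item Section~\ref{s:reg} shows that minimizers are regular, and proves Theorems~\ref{t:A} and \ref{t:B}(i).
\item Section~\ref{s:uniq} proves the rest of Theorem~\ref{t:B}.
\end{itemize}

\section{Preliminaries}\label{s:pre}

We take $\ddc=2i\partial\bar\partial$. For a real form $\alpha=2i\,\alpha_{j\bar k}dz^j\wedge d\bar z^k$ and a $(1,0)$-vector $U$, put $\alpha(U)=\alpha_{j\bar k}U^j\overline{U^k}$. Traces, norms and covariant derivatives refer to the metric $\ho$ under discussion, and formulas are written in its normal coordinates. Thus
\[
\Delta f=f_{j\bar j},\qquad \langle df,dg\rangle=\re f_jg_{\bar j},\qquad f^\sharp=f_{\bar j}\partial_j,\qquad \alpha f^\sharp=\alpha_{k\bar j}f_{\bar k}\partial_j .
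\]

\subsection{Weighted cscK metrics on a pair}
Let $X$ be normal, connected and $n$-dimensional, and let $D$ be an effective $\mathbb Q$-divisor with $(X,D)$ klt. Fix a functorial log resolution $\pi:Y\to X$, which is an isomorphism over $\Xo$, and write $Y\setminus\Xo=\bigcup E_i$. We omit $\pi^*$ from the notation. The group $\Aut_0(X,D)$ lifts to $Y$, and $\Aut_{\rm red}(X,D)$ is the identity component of the kernel of its action on the Albanese torus of $Y$. All data are $\T$-invariant, except in Lemma~\ref{l:sob}.

Let $r_i\le e^{-1}$ be the squared norm of the canonical section of $\mathcal O(E_i)$ for a metric of curvature $\vartheta_i$. We can choose these metrics and $c_i>0$ so that $\om_Y=\om-\sum c_i\vartheta_i$ is K\"ahler. Then
\[
\rho=\sum c_i\log r_i\qquad\text{satisfies}\qquad\om+\ddc\rho=\om_Y\quad\text{on }\Xo .
\]
The adapted measure of a smooth metric on $K_X+D$ has the form $\mu=\prod r_i^{e_i}\,dV$, with $dV$ a smooth volume form on $Y$ and $e_i>-1$. Moreover $e_i>0$ only if $E_i$ is exceptional. On $\Xo$, the form $\theta=\Ric(\mu)=-\ddc\log\mu$ is the restriction of a smooth form on $X$. Fix $A_0$ with $\pm\theta\le A_0\om$.

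For small $\e>0$ put
\[
\om_\e=\om+\e\om_Y,\qquad\mu_\e=\prod(r_i+\e)^{e_i}dV,\qquad\delta=1/|\log\e| .
\]
Let $\cH_\e$ be the space of invariant K\"ahler potentials for $\om_\e$, and write $\ho=\om_\e+\ddc\vp$. The value $\e=\delta=0$ refers to $\om$ and $\mu$.

A basis of $\operatorname{Lie}\T$ gives commuting holomorphic vector fields $V_a$ on $Y$. A moment map $m_\alpha$ of a closed form $\alpha$ satisfies $\partial_{\bar k}m^a_\alpha=\alpha_{j\bar k}V_a^j$. We normalize
\[
m^a=m^a_{\ho}=m^a_\om+\e m^a_{\om_Y}+V_a\vp,\qquad m^a_\theta=-\dv_\mu V_a .
\]
The image of $m$ is independent of $\vp$ and close to the polytope $m_\om(Y)$. We extend $v,w$ to a neighbourhood of that polytope. Put $h=\log v(m)$, and let $\Lambda_a,\Lambda_{ab}$ be the first and second derivatives of $\log v$ at $m$. Define
\[
\tr_v\alpha=\tr\alpha+\Lambda_am^a_\alpha,\qquad\dv_vW=\re(\nabla_jW^j+h_jW^j),\qquad\Delta_vf=\dv_vf^\sharp=\Delta f+\Lambda_aV_af .
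\]
\emph{An integral with no indicated measure is taken against} $\MA_v=v(m)\ho^n$. Thus $\int f\dv_vW=-\int\re W(f)$. We always write
\[
\MA_v=e^F\mu_\e,\qquad S=\tr\om .
\]
The $(v,w)$-cscK equation on $\Xo$ is
\begin{equation}\label{e:csck}
\Delta_vF=\tr_v\theta-w(m).
\end{equation}
This is the normalization of \cite{BJT}; Lahdili's second weight is $vw$. Our standing assumption on the weights is that $\int(\tr_v\theta-w(m))=0$ for $\ho=\om$.

The function $V_a\log r_i$ extends smoothly to $Y$. Hence $V_a\rho$, $V_a\log(r_i+\e)$, $\dv_{\mu_\e}V_a$ and $\Ric(\mu_\e)(V_a)$ are bounded uniformly in $\e$. In particular
\begin{equation}\label{e:lapm}
\Delta_vm^a=V_aF+O(1),\qquad\Delta_v\vp=n-\tr\om_\e+O(1),\qquad\Delta_v\rho=\tr\om_Y-S+O(1).
\end{equation}

\subsection{Variational picture}
On $\cH_\e$, let $\bE$, $\bE_{vw}$ and $\bE^\theta_v$ be the primitives of $\ho^n$, $w(m)\MA_v$ and $(\tr_v\theta)\MA_v$ that vanish at $0$. The entropy and the perturbed Mabuchi functional are
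\[
\bH_\e=\int F,\qquad\bM_\e=\bH_\e-\bE^\theta_v+\bE_{vw}.
\]
We use the following known facts.

\smallskip\noindent
(P1) There is $\alpha_0>0$ such that $\int e^{-\alpha_0\psi}\mu_\e\le C$ for all $\om_\e$-psh $\psi$ with $\sup\psi=0$. If $\ho^n=f\mu_\e$ with $f$ bounded in $L^p(\mu_\e)$ for some $p>1$, then $\operatorname{osc}\vp$ is bounded uniformly in $\e$ \cite{EGZ,DP}.

\smallskip\noindent
(P2) Let $\e_j\ge0$ tend to $0$, and let $\vp_j$ be invariant $\om_{\e_j}$-psh functions of finite energy converging in $L^1$ to $\vp$. Then $\limsup\bE(\vp_j)\le\bE(\vp)$. The convergence is \emph{strong} if $\bE(\vp_j)\to\bE(\vp)>-\infty$; for $\e_j=0$ this is convergence in the Darvas metric $d_1$. The measure $\MA_v$ and the energies extend to $\cE$ and converge along strongly convergent sequences. The energies are bounded on $d_1$-bounded sets, and $(\inf v)\ho^n\le\MA_v\le(\sup v)\ho^n$. See \cite[\S\S2--4]{BJT}. These statements involve only $\om$ and a form with $\pm\theta\le A_0\om$, not the discrepancies. They define $\bH=\bH_0$ and $\bM=\bM_0$ on $\cE$, with value $+\infty$ when the entropy is infinite. Along a strongly convergent sequence, $\bM(\vp)\le\liminf\bM_{\e_j}(\vp_j)$.

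\smallskip\noindent
(P3) A sequence as in (P2) with $\sup\vp_j=0$ and bounded entropy has a strongly convergent subsequence \cite{BBEGZ}, \cite[\S2]{BJT}.

\smallskip\noindent
(P4) Two points of $\cE$ are joined by a psh geodesic. It has constant $d_1$-speed, depends continuously on its endpoints, and $\bE$ is affine along it. It is uniformly Lipschitz in $t$ if the endpoints are bounded. The group $\TC$ acts by isometries preserving $\bE$, and $\bJ$ is comparable to $d_1(0,\cdot)$ on $\{\bE=0\}$ up to an additive constant \cite[\S1]{BJT}. Changing the reference form or the adapted measure changes $\bM$ by a constant. So $\bM(\gamma\cdot\vp)-\bM(\vp)$ is a character of $\TC$, and it is trivial if $\bM$ is bounded below.

\smallskip\noindent
(P5) For a measure $\nu$ of mass $\int\om^n$ and finite entropy, put $\bF_\nu(\vp)=\int\vp\,\nu-\bE(\vp)$. The equation $\ho^n=\nu$ has a solution in $\cE$, unique up to constants, and it is the only minimizer of $\bF_\nu$ \cite{BBGZ}. By (P1) and Jensen's inequality, if $\sup\vp=0$ then
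\[
d_1(0,\vp)-C\le\bF_\nu(\vp)\le d_1(0,\vp),
\]
where $C$ depends only on the entropy of $\nu$.

\subsection{Useful facts}
If $|\vp|\le C_0$, the Chern--Levine--Nirenberg inequality gives
\begin{equation}\label{e:cln}
\int_Y|\rho|\,\ho^j\wedge\om_Y^{n-j}\le C\qquad(0\le j\le n).
\end{equation}
Given a path $(\vp_t)$, we write $t=z_0+\bar z_0$ with $z_0\in\mathbb C/i\mathbb Z$. We regard the path as a function $\Phi$ on the total space and put $\Omega=\om_\e+\ddc\Phi$.

\begin{lem}\label{l:beta}
There are smooth forms $\beta_\e\ge0$ with $\Ric(\mu_\e)\ge\theta-\beta_\e$ and the following properties, where $C$ depends on $C_0$ but not on $\e$.
\begin{enumerate}
\item[(i)] If $\vp\in\cH_\e$ and $|\vp|\le C_0$, then $\int\tr\beta_\e\le C\delta$.
\item[(ii)] If $(\vp_t)_{t\in[0,1]}$ is a smooth path in $\cH_\e$ with $\ddot\vp\ge|d\dot\vp|^2$ and $|\vp|+|\dot\vp|\le C_0$, then
\[
\int_0^1dt\int\beta_\e(\dot\vp^\sharp)\le C\delta,\qquad\int_0^1dt\int\om(\dot\vp^\sharp)\le C .
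\]
\end{enumerate}
\end{lem}

\begin{proof}
Put $f_\e=\sum\e/(r_i+\e)$ and $\gamma_i=\vartheta_i+\ddc\log(r_i+\e)$. Then $\Ric(\mu_\e)=\theta-\sum e_i\gamma_i$, and $\gamma_i\ge\frac{\e}{r_i+\e}\vartheta_i\ge-Cf_\e\om_Y$. Let $\gamma=\sum_{e_i>0}e_i\gamma_i$ and $\beta_\e=\gamma+C'f_\e\om_Y$, with $C'$ so large that $\Ric(\mu_\e)\ge\theta-\beta_\e$ and $\pm\gamma\le\beta_\e$.

Distinguishing the cases $r_i\le\sqrt\e$ and $r_i>\sqrt\e$ gives $f_\e\le C\delta|\rho|$. The class of $\gamma$ is exceptional, so $[\gamma]\cdot[\om_\e]^{n-1}=O(\e)$. By \eqref{e:cln},
\begin{equation}\label{e:beta}
\int_Y\beta_\e\wedge\ho^j\wedge\om_\e^{n-1-j}\le C\delta\qquad(0\le j<n),
\end{equation}
which proves (i).

For (ii), extend the path by $\vp_0-C_0t$ for $t\le0$ and by $\vp_1+C_0(t-1)$ for $t\ge1$. The extended $\Phi$ is $\om_\e$-psh. Fix $\eta\in C_c^\infty(-1,2)$ with $\eta\ge0$ and $\eta=1$ on $[0,1]$. For a form $\alpha\ge0$ on $Y$ we have $\int_0^1dt\int\alpha(\dot\vp^\sharp)\le C\int\eta\,\alpha\wedge\Omega^n$. Chern--Levine--Nirenberg on the total space bounds the right side by $C$ for $\alpha=\om$, and by $C\delta$ for $\alpha=f_\e\om_Y$. Finally,
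\[
\int\eta\,\gamma\wedge\Omega^n=\sum_{j<n}\int\Phi\,\ddc\eta\wedge\gamma\wedge\Omega^j\wedge\om_\e^{n-1-j}.
\]
This involves only the restrictions of $\Omega$ to the fibres, so it is $O(\delta)$ by \eqref{e:beta}.
\end{proof}

Fix a smooth convex function $\Theta$ with $\Theta=0$ on $(-\infty,-1]$, $\Theta''>0$ on $(-1,1)$, and $\Theta(y)-\Theta(-y)=y$. The functions $\chi_L=\Theta(1+\rho/L)$ have compact support in $\Xo$, increase to $1$ as $L\to\infty$, and satisfy $\ddc\chi_L\ge-\om/L$.

\begin{lem}\label{l:lim}
Let $\vp_j\in\cH_{\e_j}$, $\e_j\to0$, be uniformly bounded and converge in $C^\infty_\loc(\Xo)$ to $\vp$, with $\ho>0$ on $\Xo$. If $f_j\to f$ locally uniformly on $\Xo$ and $|f_j|\le C(1+\tr_{\ho_j}\om_Y)$, then $\int f_j\to\int f$. Moreover, for the limit metric,
\[
\int\tr\om_Y\le C,\qquad\int(\tr_v\theta-w(m))=\int\Delta_v\vp=0,\qquad\int\big(|\Delta_v\chi_L|+|d\chi_L|^2\big)\le C/L .
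\]
\end{lem}

\begin{proof}
By \eqref{e:cln} no mass escapes from $\Xo$. For $\e>0$ the integral $\int(\tr_v\theta-w(m))$ is independent of the potential \cite[Lemma~2]{Lah}, so it tends to $0$ with $\e$. This proves all but the last estimate. That one follows from $\Delta_v\chi_L\ge-C(1+S)/L$, $\int\Delta_v\chi_L=0$ and $\int|d\chi_L|^2=-\int\chi_L\Delta_v\chi_L$.
\end{proof}

\section{A priori estimates}\label{s:est}

We study potentials $\vp\in\cH_\e$, $\sup\vp=0$, which solve
\begin{equation}\label{e:sys}
\Delta_vF=\frac{s\tr\theta}{1+\delta S}+B(\cdot,m)-qe^{-F}.
\end{equation}
Here $s\in[0,1]$, $B$ is a smooth function of a point of $Y$ and of the moment variable, and $q\ge0$ is smooth on $Y$. The denominator $1+\delta S$ is used only in Proposition~\ref{p:hess}.

We assume that $\bH_\e(\vp)\le H$, and that $B$, $q$ and their first derivatives are bounded by $A$. Derivatives along $Y$ are measured with $\om$, in the sense that $dq\wedge d^cq\le A^2\om$, and likewise for $B$. Constants depend on $A$, $H$ and the fixed data, but not on $\e$. They remain uniform if $v$ is replaced by $v^s$.

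\subsection{Uniform estimates}
The next proof uses auxiliary Monge--Amp\`ere equations as in \cite{CC,GP}.

\begin{prop}\label{p:c0}
We have $|\vp|+|F|\le C$. Moreover, there is $B_0$, depending only on the fixed data, such that if $B\ge B_0$ then $\bH_\e(\vp)\le C(A)$ holds without any entropy assumption.
\end{prop}

\begin{proof}
Put $\kappa=\alpha_0/3$. Suppose that $\psi$ is $\om_\e$-psh with $\sup\psi=0$, and that for some $K>0$ the smooth function $u=F+\kappa\psi-K\vp$ satisfies
\begin{equation}\label{e:sub}
\Delta_vu\ge1-Ce^{-F}.
\end{equation}
We claim that $e^F$ is bounded in $L^{1+p/2}(\mu_\e)$ for a small $p>0$. Since $\int e^{pu}\Delta_vu\le0$, H\"older's inequality and (P1) give
\[
\int e^{(1+p)F+p\kappa\psi}\mu_\e\le C\int e^{pF-pK\vp}\mu_\e\le C\Big(\int e^F\mu_\e\Big)^p\Big(\int e^{-\frac{pK}{1-p}\vp}\mu_\e\Big)^{1-p}\le C .
\]
A second use of H\"older's inequality, with $\int e^{-(2+p)\kappa\psi}\mu_\e\le C$, proves the claim. If $B\ge B_0$ with $B_0$ large, then \eqref{e:sub} holds for $\psi=0$ and $K=A_0$, by \eqref{e:lapm}. This proves the second assertion.

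For the first, solve $(\om_\e+\ddc\psi)^n=c\sqrt{1+F^2}\,\ho^n$ with $\sup\psi=0$. The entropy bound gives $c\ge C^{-1}$. With $K=A_0+\kappa$, the arithmetic-geometric mean inequality gives
\[
\Delta_vu\ge C^{-1}(1+F^2)^{1/2n}-C-Ae^{-F},
\]
which implies \eqref{e:sub}. By the claim and (P1), both $\vp$ and $\psi$ are bounded. Evaluating \eqref{e:sub} at a maximum of $u$ now bounds $F$ from above.

Finally let $\psi_0$ solve $(\om_\e+\ddc\psi_0)^n=c\mu_\e$. It is bounded by (P1), and
\[
\Delta_v(F+(A_0+1)\vp-\psi_0)\le C-C^{-1}e^{-F/n}.
\]
The minimum principle bounds $F$ from below.
\end{proof}

The following Sobolev inequality is a case of \cite{GPSS}. We include a short proof.

\begin{lem}\label{l:sob}
For every smooth $f$ we have $\|f^2\|_{L^{2n/(2n-1)}(\ho^n)}\le C\int(|df|^2+f^2)$.
\end{lem}

\begin{proof}
Let $g\ge0$ be smooth with $\int g^{2n}\ho^n\le1$, and solve $(\om_\e+\ddc\psi)^n=c(1+g)^n\ho^n$ with $\sup\psi=0$. By (P1), $u=\psi-\vp$ is bounded, and $\Delta u\ge C^{-1}g-n$. Integrating $f^2\Delta e^u$ by parts and using Cauchy--Schwarz gives $\int f^2e^u\Delta u\,\ho^n\le\int e^u|df|^2\ho^n$. Hence $\int f^2g\le C\int(|df|^2+f^2)$, and we conclude by duality.
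\end{proof}

\subsection{Pointwise inequalities}
For $\sigma\in\{0,\om,\om_Y\}$, put
\[
N=N_\sigma=1+\tr\sigma+|dm|^2 .
\]
Let $\mathsf a=F_{\bar j\bar k}F_k\partial_j$ and $\mathsf b=F_{\bar jk}F_{\bar k}\partial_j$, so that $(|dF|^2)^\sharp=\mathsf a+\mathsf b$. We have $\Ric(\ho)-\ddc h=\Ric(\mu_\e)-\ddc F$. Also $h_{jk}=\Lambda_{ab}m^a_jm^b_k$, because the $V_a$ are holomorphic. Commuting derivatives therefore gives
\begin{equation}\label{e:boch}
\begin{aligned}
\dv_v\mathsf a&=|F_{jk}|^2+\langle d\Delta_vF,dF\rangle+(\Ric(\mu_\e)-\ddc F)(F^\sharp),\\
\dv_v\mathsf b&=|F_{j\bar k}|^2+\langle d\Delta_vF,dF\rangle-\Lambda_{ab}V_a(F)V_b(F).
\end{aligned}
\end{equation}

\begin{lem}\label{l:point}
\begin{enumerate}
\item[(i)] There is a smooth vector field $W$ on $Y$ with $|W|\le|dF|$ and
\[
\Delta_v\log N+\dv_vW\ge N^{-1}\langle\Ric(\mu_\e),\sigma\rangle-C(N+|dF|^2).
\]
\item[(ii)] Let $\sigma\ne0$ and $u=(N+e^{F/2}|dF|^2)^{1/2}$. On any open set where $\Ric(\mu_\e)\ge-C'\sigma$, we have $\Delta_vu\ge-CNu$, with $C$ depending also on $C'$. This holds as well on $\Xo$ for $\e=0$, if $F$ is bounded.
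\end{enumerate}
\end{lem}

\begin{proof}
Cover $Y$ by finitely many open sets with holomorphic maps $\iota$ to some $\mathbb C^l$, such that $\sigma$ is the pull-back of a smooth K\"ahler metric, and $\om,\theta$ are pull-backs of smooth forms. For $\sigma=\om$ we use local embeddings of $X$, and for $\sigma=\om_Y$ coordinate charts. Then $N=|\Sigma|^2$ for the holomorphic section
\[
\Sigma=(1,\,d\iota,\,V_1,V_2,\dots)\quad\text{of}\quad\mathcal O\oplus(T^*Y\otimes\iota^*T\mathbb C^l)\oplus TY^{\oplus\dim\T}.
\]
For $\sigma=0$ the entry $d\iota$ is omitted. With $\sigma'=\sum dm^a\wedge d^cm^a$, Bochner's formula gives
\[
\Delta N\ge|\nabla\Sigma|^2+\langle\Ric(\ho),\sigma-\sigma'\rangle-CN^2 .
\]
We have the identities
\[
\langle\ddc m^a,\sigma\rangle+V_a(\tr\sigma)=\Delta m^a_\sigma,\qquad\langle\ddc m^a,\sigma'\rangle=V_a(|dm|^2).
\]
The first is the cancellation found in \cite{JP}; both of its sides equal $\nabla_j(V_a^k\sigma_{k\bar j})$. The second holds because both sides equal $\sum_bV_bV_bm^a$. Since $\pm\ddc m^a_\sigma\le C\sigma$, they give $\langle\ddc h,\sigma-\sigma'\rangle+\langle dh,dN\rangle=O(N^2)$. As $\langle\Ric(\mu_\e),\sigma'\rangle$ is bounded, we obtain
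\begin{equation}\label{e:N}
\Delta_vN\ge|\nabla\Sigma|^2+\langle\Ric(\mu_\e),\sigma\rangle-\langle\ddc F,\sigma-\sigma'\rangle-CN^2 .
\end{equation}

(i) The form $\Pi=(\sigma-\sigma')/N$ has eigenvalues in $[-1,1]$. It is a parallel contraction of $\Sigma\otimes\overline\Sigma/N$, and
\[
\nabla_p\big(\Sigma\otimes\overline\Sigma/N\big)=\big(\nabla_p\Sigma-N^{-1}N_p\Sigma\big)\otimes\overline\Sigma/N .
\]
Consequently $|\nabla\Pi|^2\le C\big(|\nabla\Sigma|^2/N-|dN|^2/N^2\big)$. By \eqref{e:N},
\[
\Delta_v\log N\ge C^{-1}|\nabla\Pi|^2+N^{-1}\langle\Ric(\mu_\e),\sigma\rangle-\langle\ddc F,\Pi\rangle-CN .
\]
Take $W=\Pi F^\sharp$. Then $|\dv_vW-\langle\ddc F,\Pi\rangle|\le C(|\nabla\Pi|+|dm|)|dF|$, and (i) follows by Cauchy--Schwarz.

(ii) Put $Q=u^2$ and
\[
\cK_1=|\nabla\Sigma|^2+e^{F/2}|F_{jk}+\tfrac12F_jF_k|^2,\qquad\cK_2=e^{F/2}|F_{j\bar k}|^2,\qquad\cK=\cK_1+\cK_2 .
\]
By \eqref{e:boch},
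\begin{multline*}
e^{-F/2}\Delta_v(e^{F/2}|dF|^2)=|F_{jk}+\tfrac12F_jF_k|^2+|F_{j\bar k}|^2+2\langle d\Delta_vF,dF\rangle\\
+\Ric(\mu_\e)(F^\sharp)+\tfrac12|dF|^2\Delta_vF-\Lambda_{ab}V_a(F)V_b(F).
\end{multline*}
Equation \eqref{e:sys} gives $|\Delta_vF|\le CN$ and $|d\Delta_vF|\le C(N^{1/2}|\nabla\Sigma|+N^{3/2}+|dF|)$. Adding \eqref{e:N}, we get
\[
\Delta_vQ\ge\cK-C\sqrt{\cK NQ}-CNQ .
\]
The eigenvalues of $(F_{j\bar k})$ are at most $\sqrt{1-1/n}\,|F_{j\bar k}|+|\Delta F|$ in absolute value, and $|\Delta F|\le C\sqrt{NQ}$. So Cauchy--Schwarz gives the Kato inequality
\[
\frac{|dQ|}{\sqrt Q}\le\sqrt{\cK_1}+\sqrt{(1-\tfrac1n)\cK_2}+C\sqrt{NQ}\le\sqrt{(2-\tfrac1n)\cK}+C\sqrt{NQ}.
\]
Therefore
\[
2u\Delta_vu=\Delta_vQ-\frac{|dQ|^2}{2Q}\ge\frac{\cK}{2n}-C\sqrt{\cK NQ}-CNQ\ge-CNQ .\qedhere
\]
\end{proof}

\subsection{Integral estimates}

\begin{prop}\label{p:int}
For $p,k\ge1$ and compact $K\subset\Xo$ we have
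\begin{gather}
\int\min(N_\om,k)^p\,(N_\om+|dF|^2)+\int_{\{N_\om\le k\}}N_\om^{p-2}|dN_\om|^2\le C_p(1+k^p\delta),\label{e:i1}\\
\int|dm|^2|dF|^2\le C,\qquad\int_KN_{\om_Y}^p\le C_{p,K}.\label{e:i2}
\end{gather}
\end{prop}

\begin{proof}
By \eqref{e:lapm} and Proposition~\ref{p:c0},
\begin{align*}
\Delta_v|m|^2&\ge|dm|^2-C|dF|^2-C,&\Delta_vF^2&\ge2|dF|^2-C(1+S),\\
\Delta_v\vp^2&\ge2|d\vp|^2-C(1+\tr\om_\e),&-\Delta_v\vp&\ge\tr\om_\e-C.
\end{align*}
Let $\sigma=\om$ and $U=\log N+K_1|m|^2+K_2F^2+\vp^2-K_3\vp$. Choose $K_1,K_2,K_3$ large, in this order. Lemmas~\ref{l:point}(i) and \ref{l:beta} then give
\begin{equation}\label{e:U}
\Delta_vU+\dv_vW\ge N+(p+1)|dF|^2+|d\vp|^2-C-\tr\beta_\e .
\end{equation}
Multiply by $\eta(U)=\min(e^U,C'k)^p$, where $e^U<C'N$. Since $0\le\eta'\le p\eta$,
\[
\int\eta\,(\Delta_vU+\dv_vW)=-\int\eta'\big(|dU|^2+\re W(U)\big)\le-\frac12\int\eta'|dU|^2+\frac p2\int\eta|dF|^2 .
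\]
Also $C\eta\le\frac12\eta N+C_p$, because $\eta\le C_pN^p$. Hence
\[
\int\eta\,(N+|dF|^2+|d\vp|^2)+\int\eta'|dU|^2\le C_p(1+k^p\delta).
\]
This gives \eqref{e:i1}, since $U-\log N$ is bounded and $|d\log N|^2\le C(|dU|^2+N+|dF|^2+|d\vp|^2)$.

For $\sigma=0$, inequality \eqref{e:U} holds without $\beta_\e$. Taking $p=1$ and $k\to\infty$ gives the first bound in \eqref{e:i2}.

For $\sigma=\om_Y$ we use P\u aun's barrier \cite{Pau}. Put $\psi^+=\sum_{e_i>0}e_i\log(r_i+\e)$. For large $C$, the form $\Xi=C\om_Y+\ddc\psi^+$ is nonnegative, and $\Ric(\mu_\e)\ge-C\om_Y-\Xi$. So
\[
N^{-1}\langle\Ric(\mu_\e),\sigma\rangle\ge-CN-\Delta_v\psi^+ .
\]
Moreover $\Delta_v(\rho-\vp)\ge\tr\om_Y-C$ on $\Xo$. Thus \eqref{e:U} holds on $\Xo$, without $\beta_\e$, after adding $\psi^++K_4(\rho-\vp)$ to $U$. For large $K_4$ the function $e^{pU}$ is $C^2$ on $Y$ and is at most $C_pN^p$. Testing with it gives $\int e^{pU}N\le C_p$. On $K$ we have $e^U\ge C_K^{-1}N$, which finishes the proof.
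\end{proof}

The next estimate is a form of Lichnerowicz's identity between the $\partial$- and $\bar\partial$-energies, applied to $\partial F$ as a section of a projective bundle.

\begin{prop}\label{p:hess}
Let $x=|dF|^2$ and $\eta=k/(k+x)$, with $k\ge1$. Then
\[
\int|F_{j\bar k}|^2\le C,\qquad\int\eta^2\big(|F_{jk}|^2+x^2\big)\le C(1+k\delta).
\]
\end{prop}

\begin{proof}
By \eqref{e:sys}, $|\Delta_vF|\le C\min(N_\om,1/\delta)$. So \eqref{e:i1}, with $p=1$ and cut-off level $1/\delta$, bounds $\Delta_vF$ in $L^2$. By \eqref{e:i2} the same is true of $\Delta F$. The first estimate now follows from the K\"ahler identity $\int|F_{j\bar k}|^2\ho^n=\int(\Delta F)^2\ho^n$.

Put $I_1=\int\eta^2|F_{jk}|^2$ and $I_2=\int\eta^2x^2$, and let $\eta'=-\eta/(k+x)$ be the derivative in $x$. Integration by parts gives
\[
\int\eta\dv_v(\mathsf a-\mathsf b)=-\int\eta'\big(|\mathsf a|^2-|\mathsf b|^2\big).
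\]
Since $|\mathsf a|^2\le x|F_{jk}|^2$, we have $\eta|F_{jk}|^2+\eta'|\mathsf a|^2\ge\eta^2|F_{jk}|^2$. Also $\eta'|\mathsf b|^2\le0$ and $\eta x\le\min(x,k)$. Using \eqref{e:boch}, we find
\[
I_1\le\int|F_{j\bar k}|^2+\int\eta x\,|F_{j\bar k}|+A_0\int S\min(x,k)+k\int\tr\beta_\e+C\int|dm|^2x .
\]
Now $S\min(x,k)\le\min(N_\om,k)(N_\om+x)$. So Proposition~\ref{p:int} gives $I_1\le C(1+k\delta+\sqrt{I_2})$.

The function $\phi(x)=\eta^2x$ satisfies $|\phi'|\le\eta^2$, and $F$ is bounded. Hence
\[
I_2=-\int F\big(\phi\,\Delta_vF+\phi'\langle dx,dF\rangle\big)\le C\sqrt{I_2}\,\big(1+\sqrt{I_1}\big).
\]
These two inequalities give the second estimate.
\end{proof}

\subsection{Conclusion}

\begin{thm}\label{t:cpt}
Consider solutions of \eqref{e:sys} with fixed $A$ and $H$, and with $B,q$ bounded in $C^\infty$.
\begin{enumerate}
\item[(i)] For fixed $\e$, they are bounded in $C^\infty(Y)$, with $\ho\ge C_\e^{-1}\om_Y$.
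\item[(ii)] A sequence of solutions with $\e_j\to0$ has a subsequence converging strongly and in $C^\infty_\loc(\Xo)$, and the entropies converge. The limit is K\"ahler on $\Xo$, solves \eqref{e:sys} with $\e=\delta=0$, and satisfies
\[
|\vp|+|F|+N_\om+|dF|^2\le C(A,H)\qquad\text{on }\Xo .
\]
\end{enumerate}
\end{thm}

\begin{proof}
\emph{Interior estimates.} Take $\sigma=\om_Y$ and the function $u$ of Lemma~\ref{l:point}(ii). On compact subsets of $\Xo$ we have $\Delta_vu\ge-CNu$, and $N$ is bounded in every $L^p$. Any fixed cut-off $\zeta$ satisfies $|d\zeta|^2\le CN$, and $\int u^2\le C$ by Proposition~\ref{p:int}. Moser iteration with Lemma~\ref{l:sob} therefore bounds $u$ locally.

So $\ho$ is locally uniformly equivalent to $\om_Y$, and $F$ and $h$ are locally Lipschitz. The equation $\ho^n=e^{F-h}\mu_\e$ gives a local $C^{2,\alpha}$ bound on $\vp$ \cite{Wang}. Schauder estimates, applied alternately to \eqref{e:sys} and to this equation, bound all derivatives. For fixed $\e$ the barrier $\rho$ can be omitted, so the same argument applies on all of $Y$. This proves (i). Together with (P3) and the bound on $F$, it also proves the convergence in (ii).

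\emph{The global bound.} Now take $\sigma=\om$. In \eqref{e:i1} and Proposition~\ref{p:hess}, let $\e\to0$ first and then $k\to\infty$. By Fatou's lemma, the limit metric satisfies
\[
\int N^p\le C_p\ \ (p<\infty),\qquad\int\big(N^{-1}|dN|^2+|F_{jk}|^2+|F_{j\bar k}|^2+|dF|^4\big)\le C .
\]
Hence $u=(N+e^{F/2}|dF|^2)^{1/2}$ lies in $W^{1,2}(\Xo,\ho)$. Since $\Ric(\mu)=\theta\ge-A_0\om$ on $\Xo$, it satisfies $\Delta_vu\ge-CNu$ there.

By truncation and the cut-offs of Lemma~\ref{l:lim}, $C_c^\infty(\Xo)$ is dense in $W^{1,2}(\Xo,\ho)$. Lemma~\ref{l:sob} passes to the limit for compactly supported functions, so it holds on all of $W^{1,2}$. It follows that the inequality for $u$ can be tested against every nonnegative function in $W^{1,2}$, in particular against $u\min(u,k)^p$. Moser iteration gives $\sup u\le C$.
\end{proof}

\section{Singular solutions are minimizers}\label{s:conv}

\subsection{Variation formulas}
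Along a smooth path, put $c=\ddot\vp-|d\dot\vp|^2$ and $D_t=\partial_t-\langle d\dot\vp,d\,\cdot\,\rangle$. We have $\dot F=\Delta_v\dot\vp$, so $\frac d{dt}\int f=\int D_tf$ for compactly supported $f$. For a closed form $\alpha$ with a moment map, direct differentiation gives
\begin{equation}\label{e:Dt}
D_t\dot\vp=c,\qquad D_tm=0,\qquad D_t\tr_v\alpha=-\dv_v(\alpha\dot\vp^\sharp).
\end{equation}
Let $Z=\partial_{z_0}-\dot\vp^\sharp$. It is $\Omega$-orthogonal to the fibres, and $\Omega(Z)=c$. Define
\[
\cL f=(\ddc f)(Z)=\ddot f-2\langle d\dot f,d\dot\vp\rangle+(\ddc f)(\dot\vp^\sharp),\qquad\cP=\cL+c\Delta_v .
\]
On $Y$, formula \eqref{e:Dt} yields
\begin{equation}\label{e:second}
\frac{d^2}{dt^2}\bE^\theta_v=\int\big(\theta(\dot\vp^\sharp)+c\tr_v\theta\big),\qquad\frac{d^2}{dt^2}\bE_{vw}=\int c\,w(m),\qquad\frac{d^2}{dt^2}\int f=\int\cP f .
\end{equation}
For the last identity, differentiate $\int(\dot f+\dot\vp\Delta_vf)$ and apply \eqref{e:Dt} to $\alpha=\ddc f$.

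We also need the pointwise identity
\begin{equation}\label{e:schu}
\cL F=\Ric(\mu_\e)(\dot\vp^\sharp)+|\bar\partial\dot\vp^\sharp|^2+\Delta_vc .
\end{equation}
To check it, choose fibred holomorphic coordinates in which, at the given point, $\Omega_{0\bar k}=0$, $\Omega_{j\bar k}=\delta_{jk}$ and $d\Omega_{j\bar k}=0$ for $j,k\ge1$. There
\[
\cL\log\det(\Omega_{j\bar k})=\partial_j\partial_{\bar j}\Omega_{0\bar0}=\Delta c+|\bar\partial\dot\vp^\sharp|^2,\qquad Zm^a=0,\qquad\cL m^a=V_ac .
\]
So $\cL h=\Lambda_aV_ac$, and \eqref{e:schu} follows.

\subsection{Almost convexity}
For $\lambda\in(0,1)$, put
\[
\ell=-\lambda^{-1}-A_0\vp,\qquad y=F+\lambda\rho-\ell,\qquad\widetilde F=\ell+\Theta(y).
\]
The function $\widetilde F$ is smooth on $Y$. Let $\bM^\lambda_\e$ be $\bM_\e$ with $\int F$ replaced by $\int\widetilde F$. We have $F+\lambda\rho\le\widetilde F\le F+\Theta(\ell-F)\le F+Ce^{\ell-F}$. So \eqref{e:cln} gives
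\begin{equation}\label{e:close}
|\bM^\lambda_\e(\vp)-\bM_\e(\vp)|\le C(C_0)\,\lambda\qquad\text{if }|\vp|\le C_0 .
\end{equation}

By Chen \cite{Chen}, any $\vp_0,\vp_1\in\cH_\e$ are joined by a smooth \emph{$\kappa$-geodesic}, that is, a solution of $c\,\ho^n=\kappa\mu_\e$, for each $\kappa\in(0,1]$. It satisfies $\ho\le C\om_Y$ with $C$ independent of $\kappa$. By the comparison principle and convexity in $t$, we have $|\dot\vp|\le\sup|\vp_1-\vp_0|+o(1)$ as $\kappa\to0$.

\begin{lem}\label{l:almost}
Suppose $|\vp_0|,|\vp_1|\le C_0$. For all sufficiently small $\kappa$, depending on $\e$, $\lambda$ and the endpoints, the $\kappa$-geodesic satisfies
\[
\int_0^1\Big(\frac{d^2}{dt^2}\bM^\lambda_\e(\vp_t)\Big)_-dt\le C(C_0)\,(\lambda+\delta).
\]
\end{lem}

\begin{proof}
Write $\Theta',\Theta''$ for their values at $y$. The chain rule gives
\[
\cP\widetilde F\ge\Theta'\,\cP(F+\lambda\rho)+(1-\Theta')\,\cP\ell+\Theta''c|dy|^2 .
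\]
We have $\cL\vp=c-\om_\e(\dot\vp^\sharp)$, $\theta\le A_0\om_\e$ and $\ddc\rho\ge-\om$. Hence
\[
\cP\ell\ge\theta(\dot\vp^\sharp)+c\tr_v\theta-Cc,\qquad\cP\rho\ge-\om(\dot\vp^\sharp)-Cc(1+S).
\]
Together with \eqref{e:second} and \eqref{e:schu}, this gives
\[
\frac{d^2}{dt^2}\bM^\lambda_\e\ge-\int(\beta_\e+\lambda\om)(\dot\vp^\sharp)-C\int c\,(1+\Theta'S)+\int\big(\Theta'(\Delta_vc+c\Delta_vF)+\Theta''c|dy|^2\big).
\]
The first term is controlled by Lemma~\ref{l:beta}(ii). It remains to show that the other two are bounded below by $-O(\kappa)$. Note that $\int c=O(\kappa)$.

On the support of $\Theta'$, the function $F$ is bounded below independently of $\kappa$. As $\ho\le C\om_Y$, the trace $S$ is bounded there. This handles the second term.

Since $c=\kappa e^{h-F}$, we have $dc=c\,(dh-dF)$. Integrating by parts, the third term equals
\[
\int c\,\Theta'\langle dF-dh,dF\rangle+\int c\,\Theta''\langle dy-dh,dy\rangle\ \ge\ -C\int c\,|dh|^2 .
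\]
Finally $|dh|^2\le C\sum\ho(V_a)$ is bounded independently of $\kappa$.
\end{proof}

\begin{lem}\label{l:rec}
Let $\psi\in\cE$ have finite entropy. There are bounded $\psi_k\in\cE$ with $\psi_k\to\psi$ in $d_1$ and $\bM(\psi_k)\to\bM(\psi)$. Each $\psi_k$ is the strong limit of a uniformly bounded family $\psi_{k,\e}\in\cH_\e$ with $\bM_\e(\psi_{k,\e})\to\bM(\psi_k)$.
\end{lem}

\begin{proof}
Write $(\om+\ddc\psi)^n=f\mu$. Choose invariant $g_k\in C_c^\infty(\Xo)$ with $e^{g_k}\to f$ and $g_ke^{g_k}\to f\log f$ in $L^1(\mu)$. By Yau's theorem, solve
\[
(\om_\e+\ddc\psi_{k,\e})^n=c_{k,\e}\,e^{g_k}\mu_\e,\qquad\sup\psi_{k,\e}=\sup\psi .
\]
The uniform bound for fixed $k$ follows from (P1). The strong convergence, as $\e\to0$ and then $k\to\infty$, follows from (P3) and the uniqueness in (P5).

For functions that are $C\om_Y$-psh, $L^1$ convergence implies $L^1$ convergence of the first derivatives. So the moment maps converge in measure. By dominated convergence, the densities of $\MA_v$ and their entropies converge. The energies converge by (P2).
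\end{proof}

The next statement is known in several cases; see \cite{BB,PTT}.

\begin{prop}\label{p:convex}
The functional $\bM$ is convex along psh geodesics in $\cE$.
\end{prop}

\begin{proof}
It suffices to prove $\bM(\vp_t)\le(1-t)\bM(\vp_0)+t\bM(\vp_1)$ for all endpoints of finite entropy. By (P4) and lower semicontinuity, we may assume the endpoints are of the form $\psi_k$ in Lemma~\ref{l:rec}.

Take $\e_j,\lambda_j\to0$, and join the approximating endpoints by $\kappa_j$-geodesics $\vp^j_t$, with $\kappa_j\to0$ small enough for Lemma~\ref{l:almost}. These paths are uniformly Lipschitz in $t$. Any $L^1$ limit $\vp_t'$ is a subgeodesic with the given endpoints, so $\vp'_t\le\vp_t$. Since $\frac{d^2}{dt^2}\bE(\vp^j_t)=O(\kappa_j)$, (P2) gives $\bE(\vp'_t)\ge\lim\bE(\vp^j_t)=\bE(\vp_t)$. So $\vp^j_t\to\vp_t$ strongly. The inequality now follows from Lemma~\ref{l:almost}, \eqref{e:close} and (P2).
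\end{proof}

\subsection{Minimality}
Let $g\in C^\infty_c(\Xo)$ be invariant, and let $\nu_\e$ be the multiple of $e^g\mu_\e$ of mass $\int\om_\e^n$. Put $\nu=\nu_0$ and
\[
R_\nu=v(m)^{-1}(1-\nu_\e/\ho^n).
\]

\begin{thm}\label{t:min}
Let $\vp\in\cE$ be bounded, with $\ho$ smooth and K\"ahler on $\Xo$ and $F$ bounded above. Suppose that for some $\tau\ge0$,
\begin{equation}\label{e:pen}
\Delta_vF=\tr_v\theta-w(m)+\tau R_\nu\qquad\text{on }\Xo .
\end{equation}
Then $\vp$ minimizes $\bM+\tau\bF_\nu$ on $\cE$.
\end{thm}

\begin{proof}
\emph{Step 1: approximation.} We construct uniformly bounded $\vp_j\in\cH_{\e_j}$, with $F_j\le C$, that converge to $\vp$ in $C^\infty_\loc(\Xo)$. By (P3) they then converge strongly.

Write $\ho^n=f\mu$. Let $\zeta_k\in C_c^\infty(\Xo)$ be invariant cut-offs equal to $1$ on an exhausting sequence of compact sets. Solve
\[
(\om_\e+\ddc\vp_{k,\e})^n=c_{k,\e}(\zeta_kf+1-\zeta_k)\mu_\e,\qquad\sup\vp_{k,\e}=\sup\vp .
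\]
These functions are uniformly bounded by (P1). As $\e\to0$, they converge in $C^\infty_\loc(\Xo)$ to the solution $\vp_k$ for $\e=0$ \cite{EGZ,Pau}. The densities are uniformly bounded and converge to $f$ in $L^1(\mu)$, so $\vp_k\to\vp$ uniformly by the stability theorem \cite{GZ}. On a fixed ball in $\Xo$ and for large $k$, the Monge--Amp\`ere measures of $\vp_k$ and $\vp$ differ by a constant factor tending to $1$. Savin's small perturbation theorem \cite{Sav} then gives $C^\infty_\loc$ convergence. A diagonal sequence has the required properties.

\emph{Step 2: the slope inequality.} It suffices to compare $\vp$ with a potential $\psi$ of the form $\psi_k$ in Lemma~\ref{l:rec}. Let $\psi_j\in\cH_{\e_j}$ be its approximations. The derivative of $\bM^\lambda_\e$ in a direction $\dot\vp$ is $\int\dot\vp\,\cR$, where
\[
\cR=\Delta_v\big(\Theta(y)+\Theta'(y)\big)-A_0\big(1-\Theta'(y)\big)-A_0\Delta_v\vp-\tr_v\theta+w(m).
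\]
The derivative of $\bF_{\nu_\e}$ is $-\int\dot\vp R_\nu$, and its second derivative along a $\kappa$-geodesic is at least $-O(\kappa)$. Join $\vp_j$ to $\psi_j$ by a $\kappa$-geodesic with $\kappa$ small. Lemma~\ref{l:almost} and \eqref{e:close} give
\[
(\bM_{\e_j}+\tau\bF_{\nu_{\e_j}})(\psi_j)-(\bM_{\e_j}+\tau\bF_{\nu_{\e_j}})(\vp_j)\ge-C\int|\cR-\tau R_\nu|-C(\lambda+\delta_j).
\]
The integral is computed at $\vp_j$, and $C$ is independent of $j$ and $\lambda$.

Since $F_j\le C$, for fixed $\lambda$ the functions $\Theta(y_j)$ are supported in a fixed compact subset of $\Xo$. By Lemma~\ref{l:lim} and (P2), we may let $j\to\infty$. It remains to prove that $\int|\cR-\tau R_\nu|\to0$ as $\lambda\to0$, where the integral is now computed at $\vp$.

\emph{Step 3.} As $\lambda\to0$, we have $y\to+\infty$ pointwise on $\Xo$. The functions
\[
\Delta_vy=\Delta_v(F+A_0\vp)+\lambda\Delta_v\rho
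\]
are dominated by a fixed integrable function. By \eqref{e:pen} and dominated convergence,
\[
\cR-\tau R_\nu-(\Theta''+\Theta''')(y)\,|dy|^2\longrightarrow0\qquad\text{in }L^1 .
\]
We have $|\Theta''+\Theta'''|(y)\le C\Theta''(y/2)$, and $\Theta(y/2)$ has compact support in $\Xo$. Integrating its Laplacian gives
\[
\int\Theta''(y/2)|dy|^2=-2\int\Theta'(y/2)\Delta_vy\longrightarrow-2\int\Delta_v(F+A_0\vp).
\]
The last integral vanishes by \eqref{e:pen}, Lemma~\ref{l:lim} and $\int R_\nu=0$.
\end{proof}

\section{Regularity of minimizers}\label{s:reg}

Throughout this section $\vp_*\in\cE$ minimizes $\bM$, and $\sup\vp_*=0$. If $\vp$ minimizes $\bM+\tau\bF_\nu$ with $\tau>0$, comparison with $\vp_*$ gives
\begin{equation}\label{e:comp}
\bF_\nu(\vp)\le\bF_\nu(\vp_*),\qquad\bM(\vp)\le\bM(\vp_*)+\tau\big(\bF_\nu(\vp_*)-\inf\bF_\nu\big).
\end{equation}
By (P5) and (P2), this bounds $\bH(\vp)$ in terms of $\vp_*$, the entropy of $\nu$, and an upper bound for $\tau$.

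\subsection{A degree argument}
Fix an invariant $g\in C_c^\infty(\Xo)$. Let $\nu_{s,\e}$ be the multiple of $e^{sg}\mu_\e$ of mass $\int\om_\e^n$. For $s\in[0,1]$ and $\tau>0$, consider
\begin{equation}\label{e:path}
\Delta_{v^s}F=s(R-\overline R)+\tau\,v(m)^{-s}\Big(1-\frac{\nu_{s,\e}}{\ho^n}\Big),\qquad R=\frac{\tr\theta}{1+\delta S}+\Lambda_am^a_\theta-w(m).
\end{equation}
Here $F$, the entropy and the mean value $\overline R$ are taken with respect to $v(m)^s\ho^n$. Since $\int S\ho^n$ is cohomological, $|\overline R|\le C$. So \eqref{e:path} has the form \eqref{e:sys}, with weight $v^s$ and $q=\tau\nu_{s,\e}/\mu_\e$.

Consider solutions with $s=1$, $\e\to0$, and bounded $\tau$ and entropy. By Theorem~\ref{t:cpt} they subconverge, and $\overline R\to0$ by Lemma~\ref{l:lim}. So the limit solves \eqref{e:pen}, and it minimizes $\bM+\tau\bF_\nu$ by Theorem~\ref{t:min}.

\begin{prop}\label{p:deg}
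For each $\tau_1>0$ there is $H_0$ such that, for all small $\e$, equation \eqref{e:path} with $(s,\tau)=(1,\tau_1)$ has a smooth solution of entropy less than $H_0$.
\end{prop}

\begin{proof}
Choose $\tau_0\ge\tau_1$ so large that $B\ge B_0$ in \eqref{e:path} for $\tau=\tau_0$ and all $s$. Let $\Gamma$ be the path in the $(s,\tau)$-plane that runs from $(0,\tau_0)$ to $(1,\tau_0)$, and then to $(1,\tau_1)$.

On the first segment, all solutions have entropy at most some $H_1$ independent of $\e$, by Proposition~\ref{p:c0}. By \eqref{e:comp}, the minimizers of $\bM+\tau\bF_\nu$ with $\tau\in[\tau_1,\tau_0]$ have entropy at most some $H_2$. Fix $H_0>\max(H_1,H_2)$.

For small $\e$, no solution along $\Gamma$ has entropy equal to $H_0$. Otherwise there would be such solutions on the second segment with $\e_j\to0$. Their limit would be a minimizer of some $\bM+\tau\bF_\nu$ with entropy $H_0>H_2$, which is impossible.

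Fix such an $\e$. Given $G\in C^{2,1/2}(Y)^\T$, write $G=G_0+c_G$, where the constant $c_G$ is chosen so that $e^{G_0}\nu_{s,\e}$ has mass $\int\om_\e^n$. By Yau's theorem, solve $\ho^n=e^{G_0}\nu_{s,\e}$ with $\vp\in C^{4,1/2}$ and $\sup\vp=0$. Let $G'$ be the unique solution of the linear equation
\[
\Delta_{v^s}(G'+sg+sh)-\tau\,v(m)^{-s}\,\frac{1-e^{-G_0}}{G_0}\,G'=s(R-\overline R).
\]
Since $h\in C^{3,1/2}$, we have $G'\in C^{3,1/2}$. So $G\mapsto G'$ is a continuous family of compact maps, parametrized by $\Gamma$. It is the zero map at $s=0$.

At a fixed point, $G+sg+sh-F$ is constant. Integrating the equation against $v(m)^s\ho^n$ and using $\int(1-e^{-G_0})\ho^n=0$ gives $c_G=0$. Thus fixed points solve \eqref{e:path}, and they are smooth by elliptic regularity.

By Theorem~\ref{t:cpt}(i), the fixed points of entropy at most $H_0$ have norm less than some $C_\e$. Consider the open subset of $\Gamma\times C^{2,1/2}(Y)^\T$ on which the entropy is less than $H_0$ and $\|G\|<C_\e$. Its boundary contains no fixed point. The Leray--Schauder degree on its slice at $s=0$ is $1$. So there is a fixed point in its slice at $(1,\tau_1)$.
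\end{proof}

\subsection{Proof of Theorems~\ref{t:A} and \ref{t:B}(i)}

\begin{thm}\label{t:reg}
The minimizer $\vp_*$ is a strong and $C^\infty_\loc(\Xo)$ limit of solutions as in Theorem~\ref{t:cpt}(ii), and it defines a singular $(v,w)$-cscK metric. The estimates of Theorem~\ref{t:A} hold. Its $C^k$ norms on compact subsets of $\Xo$ are also bounded in terms of an upper bound for $\bH(\vp_*)$.
\end{thm}

\begin{proof}
Let $\nu_*=(\om+\ddc\vp_*)^n$. Choose $g_k$ as in the proof of Lemma~\ref{l:rec}, so that the corresponding measures $\nu_k$ have bounded entropy and converge to $\nu_*$ in total variation. Choose $\tau_k\to0$ so fast that $q_k=\tau_k\nu_k/\mu$ tends to $0$ in $C^\infty(Y)$ and $dq_k\wedge d^cq_k\le\om$.

By Proposition~\ref{p:deg}, for each $k$ there are solutions of \eqref{e:path} with $s=1$ converging, as $\e\to0$ along a sequence, to a minimizer $\vp_k$ of $\bM+\tau_k\bF_{\nu_k}$. Their entropies converge to $\bH(\vp_k)$, which is bounded independently of $k$ by \eqref{e:comp}.

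Choose one of these solutions $\widetilde\vp_k\in\cH_{\e_k}$, with $\e_k<1/k$, whose entropy and $L^1$ distance are within $1/k$ of those of $\vp_k$. Theorem~\ref{t:cpt} applies to the sequence $(\widetilde\vp_k)$, with $A$ depending only on the fixed data. A subsequence converges to a potential $\vp$ solving \eqref{e:csck}. The $\vp_k$ are uniformly bounded and converge to $\vp$ in $L^1$.

Since $\nu_k\to\nu_*$ in total variation, $\int\vp_k\nu_k\to\int\vp\,\nu_*$. Since $\vp_*$ is upper semicontinuous, $\limsup\int\vp_*\nu_k\le\int\vp_*\nu_*$. By (P2) and \eqref{e:comp},
\[
\bF_{\nu_*}(\vp)\le\liminf\bF_{\nu_k}(\vp_k)\le\limsup\bF_{\nu_k}(\vp_*)\le\bF_{\nu_*}(\vp_*).
\]
So $\vp=\vp_*$ by (P5). The entropies of $\widetilde\vp_k$ therefore converge to $\bH(\vp_*)$. Hence Theorem~\ref{t:cpt}, and the interior estimates in its proof, apply with $H=\bH(\vp_*)+1$.
\end{proof}

Theorem~\ref{t:min} with $\tau=0$ and Theorem~\ref{t:reg} together prove Theorem~\ref{t:B}(i) and the estimate in Theorem~\ref{t:A}. The upper bound on $\ho$ follows from $\tr_\om\ho\le(\ho^n/\om^n)S^{n-1}$.

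\section{Uniqueness and coercivity}\label{s:uniq}

\subsection{Proof of Theorem~\ref{t:B}(ii)}
Let $\vp_0,\vp_1$ define singular $(v,w)$-cscK metrics, and let $(\vp_t)$ be the geodesic between them. By Proposition~\ref{p:convex}, each $\vp_t$ minimizes $\bM$. Their entropies are bounded by (P2). So the estimates of Theorem~\ref{t:reg} and Lemma~\ref{l:lim} hold uniformly in $t$.

\smallskip\noindent
\emph{Step 1: the geodesic is smooth over $\Xo$.} The quotients $(\vp_t-\vp_{t'})/(t-t')$ are uniformly bounded. Each solves a linear fourth order elliptic equation, obtained by averaging the linearization of \eqref{e:csck} along the segment from $\vp_{t'}$ to $\vp_t$. The coefficients and the ellipticity are locally uniformly controlled. So $t\mapsto\vp_t$ is Lipschitz with values in $C^k_\loc(\Xo)$ for every $k$.

Thus $\ddot\vp$ is the only entry of the complex Hessian of $\Phi$ not yet known to be locally bounded. It enters $\Omega^{n+1}$ linearly, with a continuous positive coefficient. By mollification, $\Omega^{n+1}=0$ gives $\ddot\vp=|d\dot\vp|^2$ in the sense of distributions. Bootstrapping shows that $\Phi$ is smooth over $\Xo$, with $c=0$.

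Write $\iint$ for integration against $\MA_v\,dt$. Since $\ddot\vp\ge0$ and $F\le C$,
\begin{equation}\label{e:fin}
\iint|d\dot\vp|^2=\iint\ddot\vp\le C\int_{\Xo}\mu\int_0^1\ddot\vp\,dt<\infty .
\end{equation}

\smallskip\noindent
\emph{Step 2: the field $U=\dot\vp^\sharp$ is holomorphic.} The kernel of $\Omega$ is spanned by $Z$, and $Zm=0$. So $v(m)\Omega^n$ is closed, and $\cL$ is symmetric for $\iint$ by Stokes' theorem. Let $\eta\in C_c^\infty(0,1)$ be nonnegative, and let $\chi=\chi_L$. By \eqref{e:schu},
\begin{gather*}
\iint\eta\chi\,|\bar\partial U|^2=\iint F\,\cL(\eta\chi)-\iint\eta\chi\,\theta(U),\\
\cL(\eta\chi)=\eta''\chi-2\eta'\langle d\chi,d\dot\vp\rangle+\eta\,(\ddc\chi)(U).
\end{gather*}
Let $L\to\infty$. The middle term of $\cL(\eta\chi)$ tends to $0$ in $L^1$, by \eqref{e:fin} and Lemma~\ref{l:lim}. The last term is at least $-CL^{-1}|d\dot\vp|^2$, because $S\le C$. Its integral tends to $0$, because $\iint\cL(\eta\chi)=0$ and the mass of $\MA_v$ is constant in $t$. So it also tends to $0$ in $L^1$. As $F$ is bounded, we obtain
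\begin{equation}\label{e:rig}
\iint\eta\,|\bar\partial U|^2=\int_0^1\eta''\,\bH(\vp_t)\,dt-\iint\eta\,\theta(U).
\end{equation}

On the other hand, $\frac d{dt}\int\chi F=\int\dot\vp\,\Delta_v(\chi(1+F))$. By Lemma~\ref{l:lim} and \eqref{e:csck}, letting $L\to\infty$ gives
\[
\frac d{dt}\bH(\vp_t)=\int\dot\vp\,(\tr_v\theta-w(m)).
\]
By \eqref{e:Dt} and $S\le C$,
\[
\frac d{dt}\int\chi\dot\vp\,(\tr_v\theta-w(m))=\int\chi\,\theta(U)+O\Big(\int|d\chi||d\dot\vp|\Big).
\]
Hence $\frac{d^2}{dt^2}\bH(\vp_t)=\int\theta(U)$ as distributions. The right side of \eqref{e:rig} therefore vanishes, and $\bar\partial U=0$.

Differentiating $\ho_{j\bar k}U^j=\dot\vp_{\bar k}$ in $t$ and using $\ddot\vp=U\dot\vp$ shows that $U$ is independent of $t$. By Cartan's formula, $\im U$ preserves each $\ho_t$, and the Lie derivative of $\ho_t$ along $\re U$ is $\partial_t\ho_t$.

\smallskip\noindent
\emph{Step 3: $U$ generates a subgroup of $\Aut_{\rm red}(X,D)$.} Fix a time $t$ at which $\int|U|^2<\infty$. Since $\ho\ge C^{-1}\om$, we have $\int\om(U)\mu<\infty$. So $U$ extends holomorphically to $X_{\rm reg}$, and then to $X$ by normality.

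The field $\im U$ preserves $\ho^n=e^{F-h}\mu$, and $|dF|$ and $|dh|$ are bounded. So its divergence with respect to $\mu$ lies in $L^2(\mu)$. Near a general point of a component $\{z_1=0\}$ of $D$, this divergence is a nonzero multiple of $\im(U^1/z_1)$ plus a bounded function. Thus $U^1$ vanishes on that component, and $U$ is tangent to $D$. In particular $U$ lifts to $Y$, and $\ho_1=\exp(\re U)^*\ho_0$.

If $\alpha$ is a holomorphic $1$-form on $Y$, then $\alpha(U)$ is constant. Moreover
\[
\int\chi_L\,\alpha(U)\,\ho^n=-\int\dot\vp\,\alpha(\chi_L^\sharp)\,\ho^n\longrightarrow0,
\]
because $|\alpha|^2\le C\tr\om_Y$ is integrable. So $\alpha(U)=0$, and $U$ acts trivially on the Albanese torus.

\smallskip\noindent
\emph{Step 4: $\im U\in\operatorname{Lie}\T$.} The maps $\gamma_s=\exp(s\im U)$, $s\in\mathbb R$, preserve $\ho_0$. So $\gamma_s^*\om=\om+\ddc f_s$ with $f_s=\vp_0-\gamma_s^*\vp_0$, which is uniformly bounded. It extends smoothly to $Y$ by the $\ddc$-lemma.

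Put $u_s=\tr_{\om_Y}\gamma_s^*\om$. The Chern--Lu inequality for $\pi\circ\gamma_s:(Y,\om_Y)\to(X,\om)$ gives $\Delta_{\om_Y}\log(1+u_s)\ge-C(1+u_s)$. Also $\Delta_{\om_Y}f_s\ge u_s-C$. The maximum principle applied to $\log(1+u_s)+(C+1)f_s$ bounds $u_s$ uniformly.

By the Arzel\`a--Ascoli theorem, the group $\{\gamma_s\}$ has compact closure in $\Aut_{\rm red}(X,D)$. It commutes with $\T$, because $\dot\vp$ and $\ho$ are invariant. So it lies in $\T$ by maximality. Hence $\exp(\re U)\in\TC$, which proves (ii). \qed

\subsection{Proof of Theorem~\ref{t:B}(iii)}
Suppose that $\bM$ is $\TC$-coercive. Then it is $\TC$-invariant by (P4), so it has a minimizing sequence that is $d_1$-bounded. This sequence has bounded entropy. By (P3) and (P2) it subconverges to a minimizer, and part (i) applies.

For the converse we follow Darvas--Rubinstein \cite{DR}. Suppose that $\T$ is maximal and that a solution $\vp_0$ exists. Normalize all potentials by $\bE=0$. By (i), $\bM$ is bounded below, hence $\TC$-invariant.

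If $\bM$ is not coercive, there are $\psi_j\in\cE$ with
\[
d_j:=\inf_{\gamma\in\TC}d_1(\vp_0,\gamma\cdot\psi_j)\to\infty,\qquad\frac{\bM(\psi_j)-\bM(\vp_0)}{d_j}\to0 .
\]
We may assume $d_1(\vp_0,\psi_j)\le d_j+1/j$. Let $\psi'_j$ be the point at distance $1$ from $\vp_0$ on the geodesic to $\psi_j$. By the triangle inequality, its distance to the orbit $\TC\cdot\vp_0$ is at least $1-1/j$. By Proposition~\ref{p:convex}, $\bM(\psi'_j)\to\min\bM$. By (P3), the $\psi'_j$ subconverge to a minimizer at distance at least $1$ from that orbit. This contradicts (i) and (ii). \qed

\end{document}
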